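# The factor $n^{3/4}$ is necessary: tight query bounds for finite sums of individually smooth functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Accelerated variance reduction minimizes a strongly convex average of $n$ smooth nonconvex functions with $\tilde O(n+n^{3/4}\sqrt\kappa)$ component gradients. When every component is $L$-smooth, the best known lower bound was of order $n+\sqrt{n\kappa}$. We prove that the upper bound is optimal among all randomized algorithms, already for quadratics of polynomial dimension. The same method closes a $\sqrt n$ gap for strongly monotone equations and bilinear saddle problems, and an $n^{1/4}$ gap for finding stationary points under Lipschitz Hessians. For monotone equations and symmetric linear systems with unequal Lipschitz constants, we give faster algorithms that are optimal up to logarithms for every list of constants.

## 1. Problems and results

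Let $G=\sum_{i=1}^nG_i:\mathbb R^d\to\mathbb R^d$ be $\mu$-strongly monotone with zero $x^*$. Each $G_i$ is $L_i$-Lipschitz, with $L_i>0$. A query $(i,x)$ returns $G_i(x)$. Put $\kappa=\sum_iL_i/\mu$.

An average of $L$-Lipschitz components is the case $L_i=L/n$, $\kappa=L/\mu$. This assumption is called *individual smoothness*. We consider two classes.

- **Class 1** consists of all such systems.
- **Class 2** consists of those with $G_i(x)=A_ix-b_i$ and $A_i$ symmetric, possibly indefinite. This is the minimization of a strongly convex sum of nonconvex quadratics.

An algorithm *solves* a class if, on every instance, it outputs $\hat x$ with $\|\hat x-x^*\|\le\varepsilon\|x^*\|$ with probability at least $2/3$. Let $\mathsf Q_r$ be the least worst-case expected number of queries needed to solve Class $r$ in all dimensions. Algorithms may be randomized and adaptive, and no span assumption is made. The letters $c,C$ denote positive universal constants, except where defined otherwise.

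### Previous results

The table gives the best known bounds under individual smoothness, with logarithms omitted. The parameters of the last row are defined in Theorem 2.

| Problem | Upper bound | Previous lower bound |
|---|---|---|
| Strongly convex sum of nonconvex functions | $n+n^{3/4}\sqrt\kappa$ [2,3,4] | $n+\sqrt{n\kappa}$ [5] |
| Strongly monotone equations and saddle problems | $n+\sqrt n\,\kappa$ [7,8] | $n+\kappa$ [9] |
| Stationary points, Lipschitz Hessian, high accuracy | $n^{3/4}L^{1/2}\rho^{1/4}\Delta\varepsilon^{-7/4}$ [10] | $n^{1/2}L^{1/2}\rho^{1/4}\Delta\varepsilon^{-7/4}$ [11] |

Matching lower bounds were known under the weaker assumption of *mean-square* smoothness [6,9,11]; see also [13]. Those instances have components that are only $\Theta(\sqrt nL)$-smooth.

Zhou [11] (November 2026) records the first and third gaps as open, including the question of whether Katyusha X [4] is optimal. Diakonikolas [12] records the second. Peng et al. [14] recently closed the corresponding gaps for general nonconvex and Polyak–Łojasiewicz sums, which do not require a convex or monotone average.

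### New results

We close all three gaps.

**Theorem 1.** Let $L_i=L/n$, $\kappa\ge8$ and $\varepsilon\le1/64$. For $r\in\{1,2\}$,
$$\mathsf Q_r\ge c\left(n+\frac{n\log(1/\varepsilon)}{\log\big(1+(\sqrt n/\kappa)^{1/r}\big)}\right).$$
This is tight up to a constant factor if also $\varepsilon\le1/\kappa$. In particular,
$$\mathsf Q_2\ge c\big(n+n^{3/4}\sqrt\kappa\log\tfrac1\varepsilon\big),\qquad \mathsf Q_1\ge c\big(n+\sqrt n\,\kappa\log\tfrac1\varepsilon\big).$$
The hard instances have dimension polynomial in $n,\kappa,1/\varepsilon$. For $r=1$, each hard component is the saddle operator of a strongly convex–strongly concave quadratic with bilinear coupling.

Consequently Katyusha X, which also handles nonquadratic functions, is optimal for $\kappa\ge\sqrt n$ and $\varepsilon\le1/\kappa$.

**Theorem 2.** Consider $f=\frac1n\sum_if_i$, where $\|\nabla^2f_i\|\le L$, each $\nabla^2f_i$ is $\rho$-Lipschitz, and $f(0)-\inf f\le\Delta$. A query $(i,x,h)$ returns $f_i(x)$, $\nabla f_i(x)$ and $\nabla^2f_i(x)h$. Suppose $\varepsilon\le cL^2/(n\rho)$ and $\rho^{1/2}\Delta\varepsilon^{-3/2}\ge C$. Any randomized algorithm that finds $\hat x$ with $\|\nabla f(\hat x)\|\le\varepsilon$, with probability at least $2/3$ on every instance, needs a query budget of at least
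$$c\,n^{3/4}L^{1/2}\rho^{1/4}\Delta\,\varepsilon^{-7/4}.$$

This matches FastCubic [10] up to logarithms. It therefore also determines the complexity of finding approximate local minima in this range.

For unequal constants, write $\|\mathbf L\|_p=(\sum_iL_i^p)^{1/p}$.

**Theorem 3.** Let $\kappa\ge8$ and $\varepsilon\le1/64$. Put $\Lambda_1=\|\mathbf L\|_{2/3}/\mu$ and $\Lambda_2=(\|\mathbf L\|_{2/5}/\mu)^{1/2}$. For all $L_1,\dots,L_n$ and $r\in\{1,2\}$,
$$c\left(n+\frac{\Lambda_r\log(1/\varepsilon)}{(\log en)^{1+1/(2r)}}\right)\le\mathsf Q_r\le C(n+\Lambda_r)\log\frac\kappa\varepsilon .$$

Previous variance-reduced methods have $\sqrt n\|\mathbf L\|_1$ [8] or $\|\mathbf L\|_{1/2}$ [12] in place of $\|\mathbf L\|_{2/3}$. They have $n^{3/2}\|\mathbf L\|_1$ [2] in place of $\|\mathbf L\|_{2/5}$. Our quantities are never larger and can be polynomially smaller. For example, if $L_i=i^{-3/2}$, both earlier quantities for Class 1 are of order $\sqrt n$, whereas $\|\mathbf L\|_{2/3}$ is of order $\log^{3/2}n$.

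## 2. The idea

Horváth and Richtárik [1] analyze variance reduction for an arbitrary random subset $S\subseteq[n]$ with marginals $p_i$. They show that no sampling has a better variance bound than independent sampling with the same marginals, for which
$$\mathbb E\Big\|\sum_{i\in S}\frac{\zeta_i}{p_i}-\sum_i\zeta_i\Big\|^2=\sum_i\Big(\frac1{p_i}-1\Big)\|\zeta_i\|^2.\tag{1}$$
Optimizing over all samplings thus reduces to optimizing the marginals. Our algorithms come from this principle.

Our lower bounds resemble the optimality statement, with algorithms in place of samplings. If the $\zeta_i$ are orthogonal, (1) holds for *every* sampling, and the unsampled terms are orthogonal to everything sampled. Earlier hard instances obtain orthogonality from disjoint supports, so the sum of the matrices has about the same norm as one summand. Independent Gaussian matrices $W_i$ also give nearly orthogonal vectors $W_1b,\dots,W_nb$, but their sum is $\sqrt n$ times larger than each summand.

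We show that this obstruction persists through adaptive queries. At depth $k$, the terms are indexed by words in $[n]^k$. The sampled set becomes the set of words that occur as subsequences of the algorithm's index sequence.

## 3. Adaptive algorithms sample subsequences

A GOE matrix is a symmetric $d\times d$ matrix whose entries on and above the diagonal are independent centered Gaussians. The variance is $2/d$ on the diagonal and $1/d$ elsewhere. Its law is orthogonally invariant, and by [18, Theorem II.11],
$$\Pr(\|W\|>2+t)\le2e^{-dt^2/4}.\tag{2}$$

Let $W_1,\dots,W_n$ be independent GOE matrices, so that $W=n^{-1/2}\sum_iW_i$ is also GOE. Let $b$ be an independent uniform unit vector. Define
$$\psi_{-1}=0,\qquad\psi_0=b,\qquad\psi_{k+1}=W\psi_k-\psi_{k-1}.$$

**The game.** A player with private randomness adaptively requests at most $N$ products $W_ix$. At one moment of its choice, it is shown $b$. At the end it announces at most two vectors. Let $V$ be the span of all vectors it has submitted, received or announced.

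Let $\mathcal I$ be the sequence of indices requested after $b$ was shown, and let $t$ be its length. Let $m_k$ be the fraction of words in $[n]^k$ that are subsequences of $\mathcal I$, not necessarily contiguous. Then $m_0=1$, the sequence $m_k$ is nonincreasing, and
$$m_k\le\binom tk n^{-k}\le\Big(\frac{et}{nk}\Big)^k\qquad(k\ge1).\tag{3}$$

**Proposition 4.** Let $D\in\mathbb N$ and $\delta\in(0,1)$. Suppose $d$ exceeds a fixed polynomial in $N,n,D,1/\delta$. For every player, with probability at least $1-\delta$, there are orthonormal vectors $u_0,\dots,u_{D+1}$ such that, with $u_{-1}=0$:

1. $\|u_k-\psi_k\|\le\delta$ for $0\le k\le D+1$.
2. $\|Wu_k-u_{k+1}-u_{k-1}\|\le\delta$ for $0\le k\le D$.
3. $\big\|P_V\sum_kc_ku_k\big\|^2\le\sum_km_k|c_k|^2$ for all complex $c_k$, where $P_V$ is the orthogonal projection onto $V$.

The proof uses Gaussian conditioning, as in single-matrix lower bounds [15]. Compare also the reduction to Krylov methods in [16]. The operators $C_i$ below are modeled on the creation operators of free probability [17].

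**Proof.** Condition on the private randomness. After the player finishes, we will make $n(D+1)$ additional requests, specified in Step 3. Steps 1 and 2 apply to the whole extended run.

At any moment, the *known space* is the span of all vectors submitted, received or announced so far. Its dimension is at most $R=2(N+n(D+1))+3$, and we take $d>R$.

*Step 1: conditioning.* Let $Q_i$ be the span of the vectors submitted to $W_i$ so far, and let $P_i$ project onto $Q_i^\perp$. A request $W_ix$ with $x\in Q_i$ reveals nothing. Number the other requests chronologically by $s$, and let $i_s$ be their indices.

For such a request put
$$\xi_s=\frac{P_ix}{\|P_ix\|},\qquad g_s=P_iW_i\xi_s-\tfrac12\langle\xi_s,W_i\xi_s\rangle\xi_s .$$
With $P_i'=P_i-\xi_s\xi_s^\top$, we have
$$P_iW_iP_i=g_s\xi_s^\top+\xi_sg_s^\top+P_i'W_iP_i'.\tag{4}$$
The vector $(I-P_i)W_i\xi_s$ lies in $Q_i$ and is already determined by symmetry. So the new information is exactly $g_s$, and $g_s$ belongs to the known space after the answer.

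Given the past, the matrices $P_iW_iP_i$ are distributed as compressions of independent fresh GOE matrices. This follows by induction. In an orthonormal basis of $Q_i^\perp$ beginning with $\xi_s$, the request reveals only the first row and column, and the other entries are independent of these. Showing $b$ does not affect this. Hence $g_s$ is conditionally a centered Gaussian with covariance $(P_i-\frac12\xi_s\xi_s^\top)/d$.

Let $Z$ be the known space just before the answer. It contains $Q_i$ and $\xi_s$. Let $\hat g_s$ be the normalized projection of $g_s$ onto $Z^\perp$. Conditionally, $d\|P_{Z^\perp}g_s\|^2$ is chi-squared with $d-\dim Z$ degrees of freedom. Since $|a-1|\le|a^2-1|$ for $a\ge0$,
$$\mathbb E\|g_s-\hat g_s\|^2\le\frac Rd+\frac2d+\frac{R^2}{d^2}\le\frac{4R}d .$$

Similarly, let $u_0$ be the normalized component of $b$ orthogonal to the known space $Z$ just before $b$ is shown. Then $\|b-u_0\|^2\le2\|P_Zb\|^2$, which has mean at most $2R/d$. Therefore
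$$\eta:=\|b-u_0\|+2\sum_s\|g_s-\hat g_s\|\quad\text{satisfies}\quad\mathbb E\eta\le2R^{3/2}d^{-1/2}.\tag{5}$$

*Step 2: exact identities.* Each of the vectors $u_0,\hat g_1,\hat g_2,\dots$ is orthogonal to the known space before its creation and belongs to it afterwards. So these vectors are orthonormal. Define
$$C_i=\sum_{s:\,i_s=i}\hat g_s\xi_s^\top,\qquad \mathcal C=n^{-1/2}\sum_iC_i .$$
For fixed $i$, the vectors $\xi_s$ with $i_s=i$ form an orthonormal basis of the final space $Q_i$. Thus
$$C_i^\top C_i=P_{Q_i},\qquad C_i^\top C_j=0\ \ (i\ne j),\qquad C_i^\top u_0=0.\tag{6}$$
If a unit vector $x$ lies in every final $Q_i$, then (6) and repeated use of (4) give
$$\mathcal C^\top\mathcal Cx=x,\qquad\|Wx-(\mathcal C+\mathcal C^\top)x\|\le\eta.\tag{7}$$

*Step 3: the additional requests.* For $k=0,\dots,D$, request $W_1u_k,\dots,W_nu_k$ and then set $u_{k+1}=\mathcal Cu_k$. This is not circular. After these requests $u_k$ lies in every $Q_i$, so all later terms of $\mathcal C$ annihilate it.

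By (6) and (7), $\mathcal C^\top u_{k+1}=u_k$ and $\mathcal C^\top u_0=0$. For $l\ge k$ we get
$$\langle u_l,u_k\rangle=\langle u_0,(\mathcal C^\top)^lu_k\rangle=\mathbf 1_{l=k}.$$
Moreover, (7) shows that $\varrho_k=Wu_k-u_{k+1}-u_{k-1}$ has norm at most $\eta$.

Define polynomials by $U_{-1}=0$, $U_0=1$ and $U_{k+1}(s)=sU_k(s)-U_{k-1}(s)$. Solving the recurrence gives
$$u_k-\psi_k=U_k(W)(u_0-b)-\sum_{l<k}U_{k-1-l}(W)\varrho_l .$$
We have $U_k(z+z^{-1})=\sum_{l=0}^kz^{k-2l}$. So if $\|W\|\le2\cosh\frac1{D+1}$, then $\|U_k(W)\|\le e(D+2)$ for $k\le D+1$. In that case $\|u_k-\psi_k\|\le e(D+2)^2\eta$.

By (2), (5) and Markov's inequality, items 1 and 2 hold with probability at least $1-\delta$ for polynomially large $d$.

*Step 4: only subsequences are visible.* For a word $w=w_1\cdots w_k$, put $C_w=C_{w_k}\cdots C_{w_1}$, and let $C_\emptyset=I$. For finitely many real coefficients $a_w$,
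$$\Big\|\sum_wa_wC_wu_0\Big\|^2\le\sum_wa_w^2.\tag{8}$$
Indeed, by (6) the left side equals $a_\emptyset^2+\sum_i\|C_i\sum_wa_{wi}C_wu_0\|^2$. Since $\|C_i\|\le1$, induction on the maximal word length proves (8).

For $k\ge1$, expand
$$C_wu_0=\sum_{s_1,\dots,s_k:\ i_{s_l}=w_l}\hat g_{s_k}\langle\xi_{s_k},\hat g_{s_{k-1}}\rangle\cdots\langle\xi_{s_2},\hat g_{s_1}\rangle\langle\xi_{s_1},u_0\rangle .$$
We have $\langle\xi_s,\hat g_{s'}\rangle=0$ whenever $s\le s'$. We also have $\langle\xi_s,u_0\rangle=0$ if request $s$ was made before $b$ was shown. Finally, $P_V\hat g_s=0$ if $s$ is one of the additional requests. Hence $P_VC_wu_0=0$ unless $w$ is a subsequence of $\mathcal I$.

Now $u_k=n^{-k/2}\sum_{|w|=k}C_wu_0$. In $P_V\sum_kc_ku_k$, discard the words that are not subsequences of $\mathcal I$ and apply (8) to the rest. This proves item 3 for real $c_k$. For complex $c_k$, treat the real and imaginary parts separately. ∎

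We will combine the proposition with the inverse of the tridiagonal matrix from Nesterov's classical lower bound. Let $q\in\mathbb C$ with $0<|q|<1$, let $\lambda=q+q^{-1}$, and put
$$\Gamma_{lk}=\frac{q^{|l-k|+1}-q^{l+k+3}}{1-q^2}=\sum_{a=0}^{\min(l,k)}q^{|l-k|+1+2a}.$$
Then $\Gamma_{-1,k}=0$ and $\lambda\Gamma_{lk}-\Gamma_{l-1,k}-\Gamma_{l+1,k}=\mathbf 1_{l=k}$. Also $|\Gamma_{lk}|\le(k+1)|q|^{|l-k|+1}$. Item 2 therefore gives, for $k\le D$,
$$\Big\|(\lambda-W)\sum_{l=0}^D\Gamma_{lk}u_l-u_k\Big\|\le(k+1)\big((D+1)\delta+2|q|^{D-k+1}\big).\tag{9}$$
The last term accounts for the boundary contribution $\Gamma_{D+1,k}u_D-\Gamma_{Dk}u_{D+1}$.

## 4. The lower bounds in Theorems 1 and 3

**Lemma 5.** Let $L_1\ge\dots\ge L_n$, $\kappa\ge8$ and $\varepsilon\le1/64$. Fix $j\in[n]$ and put $\sigma=\sqrt jL_j/8$. Then
$$\mathsf Q_r\ge c\left(n+\frac{j\log(1/\varepsilon)}{\log(1+(\mu/\sigma)^{1/r})}\right).$$

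**Proof.** Take an algorithm that solves Class $r$ with expected cost at most $N$. Put $\beta_i=L_i/\sum_lL_l$.

*The term $n$.* Run the algorithm on the instance $G_i(x)=\beta_i\mu x$. Adding $v$ or $-v$ to a single $G_i$, where $v\ne0$, gives two instances with no common acceptable output. If the original run never queries $i$, both modified runs coincide with it. Hence $\frac23+\frac23\le1+\Pr(i\text{ is queried})$. Summing over $i$ gives $N\ge n/3$.

*The instances.* Use the game with $j$ matrices, so that $W=j^{-1/2}\sum_{i\le j}W_i$. Set $W_i=0$ for $i>j$. For $r=2$, let
$$G_i(x)=\beta_i\big(2(\sigma+\mu)x-\sigma b\big)-\tfrac{L_j}8W_ix,\qquad\lambda=2+2\mu/\sigma .$$
For $r=1$, identify $\mathbb R^{2d}$ with $\mathbb C^d$ and let
$$G_i(z)=\beta_i(\mu z+\mathrm i\sigma b)+\mathrm i\tfrac{L_j}8W_iz,\qquad\lambda=\mathrm i\mu/\sigma .$$
With $z=x+\mathrm iy$, the latter is the operator $(\nabla_x,-\nabla_y)$ of the function
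$$\tfrac{\beta_i\mu}2(\|x\|^2-\|y\|^2)-\tfrac{L_j}8\langle x,W_iy\rangle-\beta_i\sigma\langle b,y\rangle .$$
The sums are $\sigma((\lambda-W)x-b)$ and $-\mathrm i\sigma((\lambda-W)z-b)$, respectively.

Both $\sigma$ and $\mu$ are at most $\sum_iL_i/8$. By (2), for polynomially large $d$, with probability at least $0.99$ we have $\max_i\|W_i\|\le3$ and $\|W\|\le2+\mu/\sigma$. On this event $G_i$ has Lipschitz constant at most $L_i/2+3L_i/8$, and $G$ is $\mu$-strongly monotone. So the instance is admissible, and
$$x^*=(\lambda-W)^{-1}b,\qquad\|(\lambda-W)^{-1}\|\le\sigma/\mu .$$

*The solution.* We have $\lambda=q+q^{-1}$, where

- for $r=2$: $q=e^{-\vartheta}$ and $\cosh\vartheta=1+\mu/\sigma$;
- for $r=1$: $q=-\mathrm ie^{-\vartheta}$ and $2\sinh\vartheta=\mu/\sigma$.

Since $\mu/\sigma\ge8/\kappa$, in both cases
$$1/\kappa\le\vartheta\le3\log\big(1+(\mu/\sigma)^{1/r}\big).\tag{10}$$

Stop the algorithm if it exceeds $100N$ queries. A player who is shown $b$ at the start can simulate it with $t\le200N$ products. The player announces the real and imaginary parts of $\hat x$. Apply Proposition 4 with
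$$D=\lceil\kappa\log(4\kappa/\varepsilon)\rceil,\qquad\delta=\frac{\varepsilon}{2\kappa(D+2)} .$$
On each admissible instance, the stopped algorithm succeeds with probability at least $2/3-1/100$. So there is an outcome in which the instance is admissible, the algorithm succeeds, and the conclusions of Proposition 4 hold. Fix such an outcome.

Put $\bar x=\sum_{l=0}^Dq^{l+1}u_l$ and $Y=|q|/\sqrt{1-|q|^2}$, so that $\|\bar x\|\le Y$. Since $1/Y\le1/|q|\le|\lambda|+1$, we have $\sigma/(\mu Y)\le3\sigma/\mu+2\le\kappa$. Item 1 and (9) with $k=0$ now give
$$\|x^*-\bar x\|\le\kappa Y\big((D+2)\delta+2|q|^{D+1}\big)\le\varepsilon Y .$$
In particular, $\|x^*\|\le2Y$.

*Counting.* Let $k=\lfloor\vartheta^{-1}\log(1/(8\varepsilon))\rfloor$, so that $k\le D$ and $|q|^k\ge8\varepsilon$. Suppose $m_k\le1/2$. By item 3 and Pythagoras,
$$\|\hat x-\bar x\|^2\ge\sum_{l=0}^D(1-m_l)|q|^{2l+2}\ge\tfrac12Y^2\big(|q|^{2k}-|q|^{2D+2}\big)\ge25\varepsilon^2Y^2 .$$
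Then $\|\hat x-x^*\|\ge4\varepsilon Y>\varepsilon\|x^*\|$, which contradicts success.

Thus $m_k>1/2$, and (3) gives $200N\ge t\ge jk/(2e)$. Combine this with $N\ge n/3$, with (10), and with $\log(1/(8\varepsilon))\ge\frac12\log(1/\varepsilon)$. ∎

For the lower bound in **Theorem 1**, take $j=n$, so that $\mu/\sigma=8\sqrt n/\kappa$. Then use $\log(1+8s)\le8\log(1+s)\le8s$. Only budgets $N$ below the claimed bound must be excluded, so the dimension is polynomial in $n,\kappa,1/\varepsilon$. The player can also compute the values of the quadratic components, so the bound remains true if queries return function values.

For the lower bound in **Theorem 3**, put $p=2/(2r+1)$. For every $j$, Lemma 5 gives
$$\mathsf Q_r\ge c\big(n+(j^{1/p}L_j/\mu)^{1/r}\log(1/\varepsilon)\big).$$
Choose the best $j$ and use $\sum_iL_i^p\le(\log en)\max_j jL_j^p$.

## 5. Proof of Theorem 2

We link many independent linear systems by smooth gates. Gated chains and radial truncation come from [19]. Quadratic blocks disclosed on a fixed schedule are used in [11] and in the work it builds on. The new ingredient is the block supplied by Proposition 4.

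**Constants.** Put $c_0=e^{-164}/2$, $\alpha=c_0/100$ and $\phi=1+\tanh$. Fix two smooth functions $\chi,\omega:\mathbb R\to[0,1]$ with these properties:

- $\chi$ is nondecreasing, equals $0$ on $(-\infty,\alpha]$, and equals $1$ on $[2\alpha,\infty)$.
- $\omega$ equals $1$ on $(-\infty,1]$ and $0$ on $[4,\infty)$.

Put $C_\omega=1+8\|\omega'\|_\infty$ and $B=4+4C_\omega\|\chi'\|_\infty$. Define $\pi(x)=\omega(\|x\|^2/B^2)\,x$. Then $\|\pi(x)\|\le2B$ and $\|\nabla\pi(x)\|\le C_\omega$. The second and third derivatives of $\pi$ are bounded independently of the dimension.

**One block.** Let $M\ge1$ and $K\ge K_0$ be integers, where $K_0$ is a sufficiently large universal constant. Put $q=e^{-2/K}$ and $\lambda=q+q^{-1}\in[2+4/K^2,\,3]$. In the notation of Section 3, define
$$H=K^2(\lambda-W),\qquad v=K^{-1/2}\sum_{K\le k<2K}\psi_k,\qquad v'=K^{-1/2}\sum_{40K\le k<41K}\psi_k .$$

We use Proposition 4 with $D=K^2$ and $\delta=1/(MK^5)$. Call the block *good* if the conclusions of the proposition hold, $\max_i\|W_i\|\le3$, and $\|W\|\le2+K^{-2}$. The player is specified below.

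For a good block, $H\succeq I$ and $\|v\|,\|v'\|\le2$. For $K\le l,k<41K$, item 1 and (9) give
$$\langle\psi_l,H^{-1}\psi_k\rangle=K^{-2}\Gamma_{lk}+O(K^{-2}).$$
Here $\Gamma_{lk}$ is a sum of at least $K$ terms, each at least $q^{82K}=2c_0$. So the left side is at least $c_0/K$ when $K\ge K_0$. Summing over $l$ and $k$,
$$\langle v',H^{-1}v\rangle\ge c_0,\qquad\langle v',H^{-1}v'\rangle\ge c_0.\tag{11}$$

**The function.** Take $M$ independent blocks $(W_{1j},\dots,W_{nj},b_j)$, with associated $H_j,v_j,v_j'$. For $x=(x_1,\dots,x_M)$, put $\chi_0=1$ and $\chi_j(x)=\chi(\langle v_j',\pi(x_j)\rangle)$. Define
$$f_i(x)=\frac{K^2}2\sum_{j=1}^M\big\langle x_j,(\lambda-\sqrt nW_{ij})x_j\big\rangle-\sum_{j=1}^M\chi_{j-1}(x)\,\phi(\langle v_j,x_j\rangle).\tag{12}$$
The quadratic part of the average $f$ is $\frac12\sum_j\langle x_j,H_jx_j\rangle$.

Suppose all blocks are good. Each term of the second sum in (12) has universally bounded second and third derivatives, and each block occurs in at most two terms. Hence, for a universal $C_1$,
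$$\|\nabla^2f_i\|\le C_1K^2\sqrt n,\qquad\|\nabla^3f_i\|\le C_1,\qquad f(0)-\inf f\le2M.\tag{13}$$

**Claim A.** If all blocks are good and $\|\nabla f(x)\|\le\alpha$, then $\chi_M(x)=1$.

*Proof.* The $j$th block of the gradient has the form
$$\nabla_jf=H_jx_j-a_jv_j-a_j'\nabla\pi(x_j)^\top v_j',$$
where $a_j=\chi_{j-1}(x)\phi'(\langle v_j,x_j\rangle)\in[0,1]$ and $0\le a_j'\le2\|\chi'\|_\infty$. It follows that $\|x_j\|\le\|H_jx_j\|<B$. So $\pi$ is the identity near $x_j$, and
$$x_j=H_j^{-1}(a_jv_j+a_j'v_j'+\nabla_jf).$$

Suppose $\chi_{j-1}(x)=1$ but $\langle v_j',x_j\rangle<2\alpha$. By (11), $c_0(a_j+a_j')\le4\alpha$, so $a_j+a_j'\le0.04$. Then $\|x_j\|\le0.1$ and $|\langle v_j,x_j\rangle|\le0.2$. This forces $a_j\ge1/2$, a contradiction. The claim follows by induction on $j$. ∎

**Claim B.** Consider any algorithm making $MnK$ queries to (12). For polynomially large $d$, with probability at least $0.9$, all blocks are good and $\chi_M(\hat x)=0$.

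*Proof.* Divide the queries into $M$ phases of $nK$ queries each. In the *censored run*, queries in phase $j$ are answered using only the first $j$ terms of the second sum in (12).

Fix $j$. A player of the game for block $j$ can simulate the censored run through the end of phase $j$, as follows.

- The other blocks and the algorithm's coins are its private randomness.
- A query $(i,x,h)$ costs the two products $W_{ij}x_j$ and $W_{ij}h_j$.
- At the start of phase $j$, it asks for $b_j$ and computes $v_j$ with at most $2nK$ products.
- If $j=M$, it announces $\hat x_M$.

The simulation does not need $v_j$ before phase $j$, and it never needs $v_j'$. Apply Proposition 4 to each of these $M$ players. By (2) and a union bound, all blocks are good with probability at least $0.9$.

For each player $t\le4nK$. So (3) gives $m_k\le(e/10)^k\le2^{-k}$ for $k\ge40K$. By items 1 and 3,
$$\|P_Vv_j'\|\le2^{-20K}+\sqrt K\delta<\frac\alpha{2B}.$$
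Let $x$ be a query point in phases $1,\dots,j$. The vector $\pi(x_j)$ is a multiple of $x_j\in V$ and has norm at most $2B$. Hence $|\langle v_j',\pi(x_j)\rangle|<\alpha$, and $\chi_j$ vanishes near $x$. In the same way, $\chi_M(\hat x)=0$.

Thus near every query point of phase $j$, all of $\chi_j,\dots,\chi_M$ vanish. The omitted terms are zero there, so every censored answer is the true answer. The censored and true runs coincide. ∎

**Scaling.** Replace $f_i(x)$ by $\gamma s^2f_i(x/s)$, where
$$\gamma=\sqrt{\frac{\rho\varepsilon}{C_1\alpha}},\quad s=\sqrt{\frac{C_1\varepsilon}{\alpha\rho}},\quad K=\Big\lfloor\sqrt{\frac L{C_1\gamma\sqrt n}}\Big\rfloor,\quad M=\Big\lfloor\frac\Delta{2\gamma s^2}\Big\rfloor .$$
The hypotheses of Theorem 2 ensure $K\ge K_0$ and $M\ge1$. By (13), the scaled instance is admissible when all blocks are good. Also $\gamma s\alpha=\varepsilon$.

By Claims A and B, an algorithm with budget $MnK$ receives an admissible instance and fails on it with probability at least $0.9$. Finally,
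$$MnK\ge c\,n^{3/4}L^{1/2}\rho^{1/4}\Delta\varepsilon^{-7/4}.\qquad∎$$

## 6. Upper bounds by optimal independent sampling

Rescale so that $\mu=1$. Give component $i$ an independent Poisson clock of rate $\nu_i$. This is independent sampling with $p_i=\nu_ih$ in the limit of small time steps $h$. In that limit, (1) becomes a variance of $\sum_i\|\zeta_i\|^2/\nu_i$ per unit time.

As in [1], we first analyze general rates and then optimize them. The use of Poisson clocks follows [20]. The pull toward stored points is a form of negative momentum [8,21].

Assume that
$$\nu_i\ge1,\qquad\theta_i:=8L_i^2/\nu_i^{2r},\qquad\sum_i\theta_i\le1.\tag{14}$$

**Algorithm.** The variables $x,z,\tilde x_i,\tilde z_i$ all start at $0$. Between rings, the $\tilde z_i$ are constant and
$$\dot z=x-z-\sum_iG_i(\tilde x_i)-\sum_i\theta_i\nu_i(z-\tilde z_i).$$
The other variables depend on the class.

- For $r=1$, identify $x$ with $z$ and $\tilde x_i$ with $\tilde z_i$.
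- For $r=2$, let $\dot x=z-x$ and $\dot{\tilde x}_i=\tilde z_i-\tilde x_i$.

When clock $i$ rings, query $G_i(x)$ and $G_i(z)$. Then update simultaneously, using the old values on the right:
$$z\leftarrow z-\frac{G_i(x)-G_i(\tilde x_i)}{\nu_i},\qquad\tilde x_i\leftarrow x,\qquad\tilde z_i\leftarrow z .$$
Output $x$ at time $T$.

The value $G_i(\tilde x_i)$ is always known. For $r=1$, the point $\tilde x_i$ does not move between rings. For $r=2$, it moves along the segment between two queried points, and $G_i$ is affine. So the motion between rings is an explicit linear ODE that needs no queries. The expected cost is at most $n+2T\sum_i\nu_i$.

**Lemma 6.** Under (14), $\mathbb E\|x_T-x^*\|^2\le(\kappa+2)e^{-T/4}\|x^*\|^2$.

**Proof.** Translate coordinates so that the zero of $G$ is the origin. Let $\mathcal L$ be the generator of the process. Put
$$X_i=x-\tilde x_i,\qquad Z_i=z-\tilde z_i,\qquad\Phi=\|z\|^2+\sum_i\theta_i\|\tilde z_i\|^2 .$$
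By (14),
$$\Phi\le3\|z\|^2+2\sum_i\theta_i\|Z_i\|^2.\tag{15}$$
Add the drift and jump contributions, and use $-2\langle z,Z_i\rangle+\|z\|^2-\|\tilde z_i\|^2=-\|Z_i\|^2$. This gives
$$\mathcal L\Phi\le2\langle z,\,x-z-G(x)\rangle-\sum_i\theta_i\nu_i\|Z_i\|^2+\sum_i\frac{L_i^2}{\nu_i}\|X_i\|^2.\tag{16}$$

*Case $r=1$.* Put $\Psi=\Phi$. Here $x=z$, $X_i=Z_i$ and $L_i^2/\nu_i=\theta_i\nu_i/8$. By strong monotonicity, (16) and (15),
$$\mathcal L\Psi\le-2\|z\|^2-\tfrac78\sum_i\theta_i\|Z_i\|^2\le-\Psi/4 .$$

*Case $r=2$.* Now $G(x)=Ax$ with $A\succeq I$. Put $\gamma_i=2L_i^2/\nu_i^2$ and
$$\Psi=\Phi+\langle x,Ax\rangle+\sum_i\gamma_i\|X_i\|^2 .$$
We have $\mathcal L\langle x,Ax\rangle=2\langle Ax,z-x\rangle$. Adding this to the first term of (16) gives
$$2\langle z,x\rangle-2\|z\|^2-2\langle x,Ax\rangle\le-\|z\|^2-\langle x,Ax\rangle .$$
Next, $\dot X_i=Z_i-X_i$, and $X_i$ is reset to zero at rate $\nu_i$. Hence
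$$\mathcal L\|X_i\|^2=2\langle X_i,Z_i\rangle-(2+\nu_i)\|X_i\|^2\le\frac2{\nu_i}\|Z_i\|^2-\Big(2+\frac{\nu_i}2\Big)\|X_i\|^2 .$$
Since $\gamma_i\nu_i/2=L_i^2/\nu_i$ and $2\gamma_i/\nu_i=\theta_i\nu_i/2$, we obtain
$$\mathcal L\Psi\le-\|z\|^2-\langle x,Ax\rangle-\tfrac12\sum_i\theta_i\|Z_i\|^2-2\sum_i\gamma_i\|X_i\|^2\le-\Psi/4 ,$$
where the last step uses (15).

In both cases the state grows at most exponentially in the time and in the number of rings. All its moments are therefore finite, and Dynkin's formula gives $\mathbb E\Psi_T\le e^{-T/4}\Psi_0$. In the original coordinates, $\Psi\ge\|x-x^*\|^2$ and $\Psi_0\le(\kappa+2)\|x^*\|^2$. ∎

**The upper bound in Theorem 3.** Minimizing $\sum_i\nu_i$ subject to $\sum_i\theta_i\le1$ gives $\nu_i\propto L_i^p$, with $p=2/(2r+1)$. Accordingly, take
$$\nu_i=\max\Big\{1,\ \Big(8\sum_lL_l^p\Big)^{1/(2r)}L_i^p\Big\}.$$
Since $2-2rp=p$, condition (14) holds, and $\sum_i\nu_i\le n+3\Lambda_r$. Choose $T=4\log(3(\kappa+2)/\varepsilon^2)$ and apply Markov's inequality. ∎

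**Tightness in Theorem 1.** Put $\tau=\kappa/\sqrt n$, so that $\Lambda_r=n\tau^{1/r}$. If $\tau\ge1/9$ and $\varepsilon\le1/\kappa$, the upper bound of Theorem 3 matches Theorem 1.

If $\tau<1/9$, plain SVRG suffices; compare [22]. In an epoch starting at $\tilde x$, compute $G(\tilde x)$. Then take $n$ steps
$$x\leftarrow x-\frac1{L\sqrt n}\big(G(\tilde x)+nG_i(x)-nG_i(\tilde x)\big),$$
with $i$ uniform. The estimator is unbiased and has second moment at most $2L^2(\|x-x^*\|^2+\|\tilde x-x^*\|^2)$. So $R_t=\mathbb E\|x_t-x^*\|^2$ satisfies
$$R_{t+1}\le\Big(1-\frac1{\tau n}\Big)R_t+\frac2nR_0 .$$
It follows that $R_n\le(e^{-1/\tau}+2\tau)R_0\le\sqrt\tau R_0$. Thus $O(1+\log(1/\varepsilon)/\log(1/\tau))$ epochs of $O(n)$ queries suffice, which matches Theorem 1. ∎

## 7. Scope

Theorem 3 leaves a logarithmic gap. Its accelerated upper bound ($r=2$) uses that the components are quadratic, and we do not prove it for nonquadratic functions with unequal $L_i$. Neither restriction affects the three gaps in the table, whose upper bounds were already known for nonlinear problems.
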